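\documentclass[10pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\title{Dimension-Free Bounds and Expansions\\ for the Entropic Central Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
For an isotropic probability measure $\mu$ on $\R^d$, write $\mu^n$ for the law of the normalized sum of $n$ independent samples. We show that, if $\mu$ is log-concave,
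\[
 H(\mu^n|\gamma)\leq\frac{4}{n+3}\,H(\mu|\gamma),
\]
which answers a question of Maitre. Without log-concavity, the inequality holds with the factor $2C_P/(2C_P+n-1)$, where $C_P$ is the Poincar\'e constant of $\mu$. More generally, the Edgeworth expansion of $H(\mu^n|\gamma)$ is valid to every order $k$, for all $n$ and $d$, with a remainder at most $C_k(C_P/n)^kH(\mu|\gamma)$. The proofs combine projections of the score with Stein kernels and the moment map.
\end{abstract}

\section{Introduction and preliminaries}\label{sec:intro}
Let $X_1,X_2,\ldots$ be independent random vectors in $\R^d$ whose common law $\mu$ is isotropic, that is, centered with covariance $I_d$. The law $\mu^n$ of
\[
 \frac{X_1+\cdots+X_n}{\sqrt n}
\]
tends to the standard Gaussian measure $\gamma$. We measure the speed of this convergence by the relative entropy and the relative Fisher information,
\[
 H(\mu|\gamma)=\int\log\frac{d\mu}{d\gamma}\,d\mu,\qquad
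 I(\mu|\gamma)=\int\Big|\nabla\log\frac{d\mu}{d\gamma}\Big|^2d\mu .
\]
The Poincar\'e constant $C_P(\mu)$ is the least $R$ such that $\Var_\mu F\leq R\int|\nabla F|^2d\mu$ for all locally Lipschitz $F$. It is at least $1$, and when it is finite $\mu$ has moments of all orders.

Barron \cite{Bar86} showed that $H(\mu^n|\gamma)\to0$ whenever $H(\mu|\gamma)$ is finite. In dimension one, after the entropy jump inequality of Ball, Barthe and Naor \cite{Bal03}, Artstein, Ball, Barthe and Naor \cite{Art04} and Johnson and Barron \cite{Joh04} obtained
\begin{equation}\label{eq:one-dim}
 H(\mu^n|\gamma)\leq\frac{2C_P(\mu)}{2C_P(\mu)+n-1}\,H(\mu|\gamma).
\end{equation}

In higher dimensions, the known estimates lose either in $n$ or in $d$. The entropy jump of Ball and Nguyen \cite{Bal12}, extended by Bizeul \cite{Biz21}, requires log-concavity and gives the factor $Cn^{-c/C_P(\mu)}$. Courtade, Fathi and Pananjady \cite{Cou19} obtained a bound of order $dC_P(\mu)/n$, up to a logarithm involving $n$ and $I(\mu|\gamma)$. For log-concave measures, Eldan, Mikulincer and Zhai \cite{Eld20} proved the bound $Cd^{10}(1+H(\mu|\gamma))/n$. Deng, Wang and Xu \cite{Den26} proved \eqref{eq:one-dim} on $\R^d$ with $dC_P(\mu)$ in place of $C_P(\mu)$.

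Most recently, Maitre \cite{Mai26} used stochastic localization and the solution of the Kannan--Lov\'asz--Simonovits (KLS) conjecture \cite{Biz26b,Son26} to show that, in the log-concave case,
\[
 H(\mu^n|\gamma)\leq\frac Cn\min\left\{1+\log^2(ed)\,H(\mu|\gamma)\ ,\ d\right\}.
\]
He proposed $CH(\mu|\gamma)/n$ as the ideal bound, proved it with $C=16/\kappa^2$ for $\kappa$-uniformly log-concave measures, and left open the case of measures that are not log-concave. Our first two theorems settle both questions.

\begin{theorem}\label{thm:main}
Let $\mu$ be an isotropic log-concave probability measure on $\R^d$. For every $n\geq1$,
\[
 H(\mu^n|\gamma)\leq\frac4{n+3}\,H(\mu|\gamma)\leq\frac{7d}{n+3}.
\]
\end{theorem}

The proof uses neither the KLS theorem nor the slicing theorem \cite{Kla25}. The second inequality is a form of the latter, which we recover from the first by the argument of \cite{Bal12}.

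\begin{theorem}\label{thm:poincare}
Let $\mu$ be an isotropic probability measure on $\R^d$ with $R=C_P(\mu)<\infty$. For every $n\geq2$,
\begin{align}
 H(\mu^n|\gamma)&\leq\frac{2R}{2R+n-1}\,H(\mu|\gamma),\label{eq:poincare-1}\\
 H(\mu^n|\gamma)&\leq\frac{2d(R-1)}{n-1}+6\cdot2^{-n/(2R)}H(\mu|\gamma).\label{eq:poincare-2}
\end{align}
\end{theorem}

Thus \eqref{eq:one-dim} holds unchanged in every dimension, while \eqref{eq:poincare-2} is the counterpart of the bound $d/n$. Its last term cannot be omitted: the measure $\frac12\delta_0+\frac12N(0,2)$ satisfies a Poincar\'e inequality, and all its convolution powers have an atom. We show in Proposition \ref{prop:optimal} that \eqref{eq:poincare-1} is optimal up to a universal constant, simultaneously in $n$, $d$ and $R\geq3$, and that $4/(n+3)$ cannot be replaced by $1/n$ in Theorem \ref{thm:main}. We do not determine the best numerical constants.

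For a given measure, a symmetric one for instance, the true rate may be faster than $1/n$. Our third theorem describes it to every order. Let $\kappa_m$ be the $m$-th cumulant tensor of $\mu$, and write $\kappa_m(z)=\kappa_m(z,\ldots,z)$. The Edgeworth series $D=1+\sum_{j\geq1}\eps^jD_j$ is the formal power series in $\eps$, with polynomial coefficients, given by
\begin{equation}\label{eq:edgeworth}
 D(x)\,e^{-|x|^2/2}=\exp\Big(\sum_{m\geq3}\frac{\eps^{m-2}}{m!}\,\kappa_m(-\nabla)\Big)e^{-|x|^2/2}.
\end{equation}
It is invariant under $(\eps,x)\mapsto(-\eps,-x)$. Integrating term by term, we may therefore write
\begin{equation}\label{eq:coefficients}
 \int D\log D\,d\gamma=\sum_{j\geq1}c_j(\mu)\,\eps^{2j},\qquad
 \int\frac{|\nabla D|^2}{D}\,d\gamma=\sum_{j\geq1}\alpha_j(\mu)\,\eps^{2j}.
\end{equation}
For example $c_1=|\kappa_3|^2/12$, where $|\cdot|$ is the Hilbert--Schmidt norm. Bobkov, Chistyakov and G\"otze \cite{Bob13} proved that $\sum_jc_jn^{-j}$ is the asymptotic expansion of $H(\mu^n|\gamma)$ when $\mu$ is fixed and $n\to\infty$. We obtain a non-asymptotic and dimension-free remainder.

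\begin{theorem}\label{thm:expansion}
For every $k\geq1$ there is a constant $C_k$, depending only on $k$, with the following property. For every isotropic probability measure $\mu$ on $\R^d$ with $C_P(\mu)<\infty$, and every $n\geq1$,
\[
 \Big|H(\mu^n|\gamma)-\sum_{j=1}^{k-1}\frac{c_j(\mu)}{n^j}\Big|
 \leq C_k\Big(\frac{C_P(\mu)}n\Big)^kH(\mu|\gamma).
\]
If $\mu$ and $\gamma$ have the same moments up to order $k+1$, the sum on the left vanishes.
\end{theorem}

The KLS theorem \cite{Biz26b,Son26} states that $C_P(\mu)$ is universally bounded for isotropic log-concave $\mu$. For such measures, the case $k=2$ therefore gives
\begin{equation}\label{eq:second-order}
 \Big|H(\mu^n|\gamma)-\frac{|\kappa_3|^2}{12n}\Big|\leq\frac C{n^2}H(\mu|\gamma)\leq\frac{2Cd}{n^2}.
\end{equation}
In particular, even log-concave measures converge at the rate $d/n^2$. For comparison, Colbrook and Stepaniants \cite{Col26}, building on Fathi \cite{Fat21}, obtained in this case the bound $C\sqrt{dI(\mu|\gamma)}\,n^{-1-\delta}$ with a small $\delta>0$.

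Section \ref{sec:score} collects facts on the score and on Stein kernels. Section \ref{sec:projection} gives a dimension-free version of the projection method of Johnson and Barron, and Section \ref{sec:moment} verifies its hypothesis for log-concave measures. In Section \ref{sec:polynomial} we approximate the score of $\mu^n$ by polynomials. The three theorems are proved in Section \ref{sec:bounds}.

\section{Score and Stein kernels}\label{sec:score}
We write $\|\cdot\|$ for $L^2$ norms, and $\cA$ for the smooth functions all of whose derivatives have at most polynomial growth. Let $X\sim\mu$ be isotropic with moments of all orders, and let $G\sim\gamma$ be independent of $X$. Denote by $\mu_t$ the law of $e^{-t}X+\sqrt{1-e^{-2t}}\,G$. The De Bruijn identity \cite{Bar86,Car91} reads
\begin{equation}\label{eq:debruijn}
 H(\mu|\gamma)=\int_0^\infty I(\mu_t|\gamma)\,dt.
\end{equation}
The measure $\mu_t$ is isotropic, and it is log-concave if $\mu$ is. Moreover,
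\begin{equation}\label{eq:flow}
 (\mu_t)^n=(\mu^n)_t,\qquad C_P(\mu_t)\leq1+e^{-2t}(C_P(\mu)-1)\leq C_P(\mu),
\end{equation}
since the Poincar\'e constant is subadditive under convolution.

We call \emph{regular} the measures of the form $\mu_t$ with $t>0$. Normalized weighted sums of independent copies of a regular vector are regular. A regular measure has a density $\rho=e^{-V}$ with $V\in\cA$. Indeed, if $\rho$ is the density of $Y+sG$, then
\[
 \E\big[e^{|G|^2/2}\,\big|\,Y+sG=x\big]=(2\pi s^2)^{-d/2}/\rho(x)\leq Ce^{C|x|^2},
\]
with $C$ depending on $\rho$. By Jensen's inequality the conditional moments of $G$ grow polynomially in $x$, and each $\partial^\beta\rho/\rho$ is a linear combination of them.

Until the end of Section \ref{sec:polynomial}, $\mu=e^{-V}dx$ is regular and $I=I(\mu|\gamma)$. Its \emph{relative score} is the gradient field $u(x)=\nabla V(x)-x$, so that $I=\|u\|^2$. For $F\in\cA$ we have $\E[F\nabla V]=\E\nabla F$, functions being evaluated at $X$. Hence the coordinates of $u$ are orthogonal to affine functions, and the Fisher information matrix is
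\[
 J=\E[\nabla V\otimes\nabla V]=\E\nabla^2V=I_d+\E[u\otimes u].
\]
We always work in an orthonormal basis $(e_b)$ in which
\[
 J=\operatorname{diag}(\lambda_1,\ldots,\lambda_d),\qquad\text{so that}\qquad\lambda_b\geq1,\quad I=\sum_b(\lambda_b-1).
\]
Let $Z=\sum_i\theta_iX_i$ with $\sum_i\theta_i^2=1$, and let $f$ be its relative score. For $F\in\cA$,
\begin{equation}\label{eq:score-sum}
 \E[F(Z)f(Z)]=\E[\nabla F(Z)-ZF(Z)]=\sum_i\theta_i\,\E[F(Z)u(X_i)].
\end{equation}
In particular $\|f(Z)\|^2\leq I$, by the Cauchy--Schwarz inequality.

The next construction and the first bound in \eqref{eq:sigma} are due to \cite{Cou19}. It is the second bound that will remove the dimension.

\begin{lemma}\label{lem:stein}
Assume that $C_P(\mu)\leq R$. There is a linear operator $\cS$ of norm at most $\sqrt R$, from the centered functions of $L^2(\mu)$ to $L^2(\mu;\R^d)$, such that
\begin{equation}\label{eq:riesz}
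 \E[wF]=\E\ip{\cS w}{\nabla F}\qquad(F\in\cA).
\end{equation}
If $w$ is orthogonal to affine functions, then $\E\cS w=0$. The matrix field $\sigma$ with columns $\sigma e_b=\cS u_b$ is centered and satisfies, for all $v\in\R^d$ and all $b$,
\begin{equation}\label{eq:sigma}
 \|\sigma v\|^2\leq(R-1)|v|^2,\qquad\|\sigma e_b\|^2\leq R\Big(1-\frac1{\lambda_b}\Big).
\end{equation}
In particular, $\sum_b\lambda_b\|\sigma e_b\|^2\leq RI$.
\end{lemma}
\begin{proof}
For centered $w$ we have $|\E[wF]|\leq\sqrt R\,\|w\|\,\|\nabla F\|$. By the Riesz theorem, a unique element $\cS w$ of the closure of $\{\nabla F:F\in\cA\}$ satisfies \eqref{eq:riesz}. Taking $F$ linear gives $\E\cS w=\E[wX]$.

Uniqueness gives $\cS\ip{\nabla V}v=v$. Hence $\cS\ip{x-s\nabla V}v=(1-s)v-\sigma v$ for $s\in\R$. As $\sigma$ is centered,
\[
 (1-s)^2|v|^2+\|\sigma v\|^2\leq R\,\|\ip{x-s\nabla V}v\|^2=R\big((1-2s)|v|^2+s^2\ip{Jv}v\big).
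\]
Take first $s=0$, and then $v=e_b$ and $s=1/\lambda_b$.
\end{proof}

\section{A variant of the Johnson--Barron inequality}\label{sec:projection}
As in \cite{Joh04,Den26}, we bound from below the non-additive part of the score of a sum by testing it against the scores of the summands. The difference is that we keep the whole matrix $J$, and use the fact that the derivative of a score is a symmetric matrix.

\begin{proposition}\label{prop:projection}
Let $K>0$, and assume that for every $\psi\in\cA$,
\begin{equation}\label{eq:criterion}
 \big(\E\ip u{\nabla\psi}\big)^2\leq KI\sum_{a,b}\frac{\|\partial_a\partial_b\psi\|^2}{\lambda_b}.
\end{equation}
If $\sum_i\theta_i^2=1$, the law $\nu$ of $Z=\sum_{i=1}^n\theta_iX_i$ satisfies
\[
 I(\nu|\gamma)\leq I\sum_{i=1}^n\frac{2K\theta_i^4}{2K\theta_i^2+1-\theta_i^2}.
\]
In particular, $I(\mu^n|\gamma)\leq\frac{2K}{2K+n-1}\,I$.
\end{proposition}
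\begin{proof}
We may assume that $I>0$ and that no $\theta_i$ vanishes. Let $f=\nabla\phi$ be the relative score of $Z$. For $i\neq j$, set
\[
 g_i=\E[f(Z)|X_i],\qquad g_{ij}=\E[f(Z)|X_i,X_j]-g_i-g_j,\qquad\beta_i=\E\ip{g_i}{u(X_i)}.
\]
Since $f(Z)$ is centered, the $g_i$ and the $g_{ij}$, $i<j$, are its projections on mutually orthogonal subspaces. Together with \eqref{eq:score-sum}, this gives
\begin{equation}\label{eq:hoeffding}
 \sum_i\theta_i\beta_i=I(\nu|\gamma)\geq\sum_i\|g_i\|^2+\frac12\sum_{i\neq j}\|g_{ij}\|^2.
\end{equation}
Clearly $\|g_i\|^2\geq\beta_i^2/I$. To bound $\|g_{ij}\|$, let $M_i=\E[\nabla^2\phi(Z)|X_i]-\E\nabla^2\phi(Z)$. Integration by parts in $X_j$ yields
\[
 \E[g_{ij}\,\partial_bV(X_j)\,|\,X_i]=\theta_jM_ie_b.
\]
The variables $\lambda_b^{-1/2}\partial_bV(X_j)$ are orthonormal. Bessel's inequality, applied conditionally on $X_i$, gives
\[
 \|g_{ij}\|^2\geq\theta_j^2\sum_b\frac{\|M_ie_b\|^2}{\lambda_b}.
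\]
Now consider
\[
 \psi(x)=\theta_i^{-1}\E[\phi(Z)|X_i=x]-\frac{\theta_i}2\ip{\E[\nabla^2\phi(Z)]\,x}x.
\]
Then $\psi\in\cA$ and $\nabla^2\psi(X_i)=\theta_iM_i$. Also $\nabla\psi(X_i)-g_i$ is linear in $X_i$, so $\E\ip u{\nabla\psi}=\beta_i$. Thus \eqref{eq:criterion} implies $\|g_{ij}\|^2\geq\theta_j^2\beta_i^2/(KI\theta_i^2)$, and \eqref{eq:hoeffding} becomes
\[
 I\cdot I(\nu|\gamma)\geq\sum_iw_i\beta_i^2,\qquad w_i=1+\frac{1-\theta_i^2}{2K\theta_i^2}.
\]
Finally, $I(\nu|\gamma)^2=(\sum_i\theta_i\beta_i)^2\leq I\cdot I(\nu|\gamma)\sum_i\theta_i^2/w_i$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{lem:K-poincare}
Inequality \eqref{eq:criterion} holds with $K=C_P(\mu)$, if this constant is finite.
\end{lemma}
\begin{proof}
We have $\E\ip u{\nabla\psi}=\sum_b\E\ip{\sigma e_b}{\nabla\partial_b\psi}$. Hence
\[
 \big(\E\ip u{\nabla\psi}\big)^2\leq\Big(\sum_b\lambda_b\|\sigma e_b\|^2\Big)\Big(\sum_b\frac{\|\nabla\partial_b\psi\|^2}{\lambda_b}\Big),
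\]
and Lemma \ref{lem:stein} bounds the first factor.
\end{proof}

\section{An estimate for the moment map}\label{sec:moment}
For log-concave measures we replace $\sigma$ by the Stein kernel that Fathi \cite{Fat19} derived from the moment map. Let $W$ be smooth and convex on $\R^d$, let $\Omega$ be an open ball, and suppose that $\nu=e^{-W}\mathbf 1_\Omega\,dx$ is a centered probability measure. We use the following facts, see \cite{Cor15} and \cite[Section 1 and Theorem 1.1]{Kla14}. There is a smooth convex function $\varphi$ on $\R^d$, tending to $+\infty$ at infinity, such that $\nabla\varphi:\R^d\to\Omega$ pushes $e^{-\varphi}dy$ forward to $\nu$. Its Hessian $\tau=\nabla^2\varphi$ is positive definite and bounded, and
\begin{equation}\label{eq:monge}
 \log\det\tau=-\varphi+W(\nabla\varphi).
\end{equation}

Up to \eqref{eq:variance}, the proof below is the thin-shell computation of Chen and Klartag \cite{Che26}, in the anisotropic form of Letwin \cite{Let26} and Bizeul \cite{Biz26}. Our addition is the lower bound \eqref{eq:curvature} on the term containing $\nabla^2W$. It makes the estimate exact in the Gaussian limit.

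\begin{lemma}\label{lem:moment}
Let $\Sigma$ be the covariance matrix of $\nu$, and let $B$ be positive definite. For every smooth $\psi$ on $\R^d$,
\[
 \Big(\int\big[\Tr(\Sigma\nabla^2\psi)-\ip x{\nabla\psi}\big]d\nu\Big)^2
 \leq\omega\int\big|B^{-1/2}\nabla^2\psi\,B^{-1/2}\big|^2d\nu,
\]
where
\[
 \omega=\Tr\big[(B\Sigma)^2\big]+\int\big[2\Tr(B^{-1}\nabla^2W)-3\ip x{\nabla W}\big]d\nu.
\]
\end{lemma}
\begin{proof}
In this proof $\E$ is the integral against $e^{-\varphi}dy$, and derivatives of $W$ and $\psi$ are evaluated at $\nabla\varphi$. Integration by parts gives
\begin{equation}\label{eq:fathi}
 \E\Tr(\tau\nabla^2\psi)=\int\ip x{\nabla\psi}\,d\nu,\qquad\text{and in particular}\qquad\E\tau=\Sigma.
\end{equation}
Set $LF=\Tr(\tau^{-1}\nabla^2F)-\ip{\nabla W}{\nabla F}$ and $\Gamma(F,F')=\ip{\tau^{-1}\nabla F}{\nabla F'}$, and write $\Gamma(F)=\Gamma(F,F)$. Differentiating \eqref{eq:monge} once shows that $LF=e^\varphi\operatorname{div}(e^{-\varphi}\tau^{-1}\nabla F)$. So $\E[F'LF]=-\E\Gamma(F,F')$ if $F'$ has compact support. Differentiating twice gives
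\[
 L\tau=-\tau+\tau\nabla^2W\tau+Q,\qquad Q_{kl}=\Tr(\tau^{-1}\partial_k\tau\,\tau^{-1}\partial_l\tau).
\]
Let $T=B^{1/2}\tau B^{1/2}$, $\cE=\sum_{k,l}\Gamma(T_{kl})$ and $U=\Tr(\nabla^2W\,\tau B\tau B\tau)\geq0$. Then
\[
 \tfrac12L|T|^2=-|T|^2+U+\Tr(B\tau BQ)+\cE.
\]
At a given point, let $(w_i)$ be an orthonormal eigenbasis of $T$ with eigenvalues $t_i$, and put $v_i=B^{1/2}w_i$. Then $\tau^{-1}=\sum_it_i^{-1}v_i\otimes v_i$ and $B\tau B=\sum_it_iv_i\otimes v_i$. The array $s_{ijk}=\nabla^3\varphi(v_i,v_j,v_k)$ is symmetric, so
\[
 \Tr(B\tau BQ)=\sum_{i,j,k}\frac{t_k}{t_it_j}s_{ijk}^2
 =\sum_{i,j,k}\frac1{2t_i}\Big(\frac{t_k}{t_j}+\frac{t_j}{t_k}\Big)s_{ijk}^2
 \geq\sum_{i,j,k}\frac{s_{ijk}^2}{t_i}=\cE.
\]
Therefore $2\cE+U-|T|^2\leq\frac12L|T|^2$.

To integrate this inequality, let $\chi_m=\eta(\varphi/m)$, where $\eta:\R\to[0,1]$ is smooth, equals $1$ on $(-\infty,1]$ and vanishes on $[2,\infty)$. With $\Theta(s)=\int_s^\infty(\eta')^2$, we have
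\[
 \E\Gamma(\chi_m)=\frac1m\E\big[\Theta(\varphi/m)L\varphi\big]\longrightarrow0,
\]
because $L\varphi=d-\ip{\nabla W}{\nabla\varphi}$ is bounded. Moreover,
\[
 \E\big[\chi_m^2(2\cE+U-|T|^2)\big]\leq-\E\big[\chi_m\Gamma(\chi_m,|T|^2)\big]
 \leq2\sup|T|\,\big(\E\Gamma(\chi_m)\big)^{1/2}\big(\E[\chi_m^2\cE]\big)^{1/2}.
\]
It follows that $\E[\chi_m^2\cE]$ stays bounded, and Fatou's lemma gives $2\E\cE+\E U\leq\E|T|^2$. The Brascamp--Lieb inequality $\Var F\leq\E\Gamma(F)$ \cite{Bra76}, applied to the entries of $T$, yields $\E|T-\E T|^2\leq\E\cE$. Since $|\E T|^2=\Tr[(B\Sigma)^2]$, we arrive at
\begin{equation}\label{eq:variance}
 \E|T-\E T|^2\leq\Tr\big[(B\Sigma)^2\big]-\E U.
\end{equation}

Now $t^3\geq3t-2$ for $t\geq0$. Hence $\tau B\tau B\tau=B^{-1/2}T^3B^{-1/2}\succcurlyeq3\tau-2B^{-1}$. The convexity of $W$, and \eqref{eq:fathi} with $\psi=W$, give
\begin{equation}\label{eq:curvature}
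 \E U\geq\int\big[3\ip x{\nabla W}-2\Tr(B^{-1}\nabla^2W)\big]d\nu.
\end{equation}
Thus $\E|T-\E T|^2\leq\omega$. By \eqref{eq:fathi}, the integral to be estimated is
\[
 \E\Tr\big[(\E T-T)\,B^{-1/2}\nabla^2\psi\,B^{-1/2}\big],
\]
and the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{corollary}\label{cor:K-logconcave}
If $\mu$ is regular and log-concave, then \eqref{eq:criterion} holds with $K=2$.
\end{corollary}
\begin{proof}
Apply Lemma \ref{lem:moment} with $B=J^{1/2}$ to the measure obtained by conditioning $\mu$ on $\{|x|<r\}$ and recentering. Let $r\to\infty$. Since $V,\psi\in\cA$, all the integrals converge by dominated convergence. The left-hand side tends to $(\E[\Delta\psi-\ip X{\nabla\psi}])^2=(\E\ip u{\nabla\psi})^2$, and
\[
 \omega\longrightarrow\sum_b\big(\lambda_b+2\sqrt{\lambda_b}-3\big)\leq2\sum_b(\lambda_b-1)=2I.
\]
Finally, for a symmetric matrix $M$,
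\[
 |J^{-1/4}MJ^{-1/4}|^2=\sum_{a,b}\frac{M_{ab}^2}{\sqrt{\lambda_a\lambda_b}}
 \leq\sum_{a,b}\frac{M_{ab}^2}2\Big(\frac1{\lambda_a}+\frac1{\lambda_b}\Big)=\sum_{a,b}\frac{M_{ab}^2}{\lambda_b}.\qedhere
\]
\end{proof}

\section{Polynomial approximation of the score}\label{sec:polynomial}
Section \ref{sec:projection} tested the score against functions of one or two summands. We now use arbitrarily many. Products of a Stein kernel of one summand and the score of another appear in the work of Nourdin, Peccati and Swan \cite{Nou13}, and the iteration of $\cS$ underlies Fathi's higher-order Stein kernels \cite{Fat21}.

In this section $C_P(\mu)\leq R<\infty$, $\eps=n^{-1/2}$, $Z=\eps\sum_{i\leq n}X_i$, and $f$ is the relative score of $Z$. A \emph{kernel of order} $r\geq1$ is a scalar or $\R^d$-valued function $h\in L^2(\mu^{\otimes r})$ which is centered in each of its $r$ variables. For $r\leq n$, and $F$ with values in the same space as $h$, set
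\[
 [F,h]=n^{r/2}\,\E\ip{F(Z)}{h(X_1,\ldots,X_r)}.
\]
By exchangeability, $h(X_1,\ldots,X_r)$ may be replaced here by the average of $h(X_{i_1},\ldots,X_{i_r})$ over all $i_1<\cdots<i_r$. Kernels evaluated on different sets of indices are orthogonal. So if $h_r$ has order $r$,
\begin{equation}\label{eq:bessel}
 \Big(\sum_r\eps^r[F,h_r]\Big)^2\leq\|F(Z)\|^2\sum_r\binom nr^{-1}\|h_r\|^2.
\end{equation}
As $\binom nr\geq(n/r)^r$, a single kernel of order $r$ satisfies
\begin{equation}\label{eq:bracket}
 |[F,h]|\leq r^{r/2}\,\|F(Z)\|\,\|h\|.
\end{equation}

Let $\Lambda_\eps(z)=|z|^2/2+\sum_{m\geq3}\eps^{m-2}\kappa_m(z)/m!$ be the formal cumulant series of $Z$. The operator $\cW_\eps=\exp(-\Lambda_\eps(\nabla))$ acts on polynomials by a finite sum. It is invertible, preserves the degree and commutes with derivatives. By \eqref{eq:edgeworth}, every polynomial $F$ satisfies
\begin{equation}\label{eq:formal-mean}
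 \E F(Z)=\big(e^{\Lambda_\eps(\nabla)}F\big)(0)=\int FD\,d\gamma,
\end{equation}
and this expression is a polynomial in $\eps$ of degree at most $\deg F$.

\begin{lemma}\label{lem:rules}
Let $r<n$ and $F,\psi\in\cA$. The kernels constructed below do not depend on $n$, $F$ or $\psi$.
\begin{enumerate}
\item[(i)] If $\xi$ is a vector kernel of order $r$, then
\[
 [\nabla F,\xi]=[F,\ip\xi{x_{r+1}}]+\eps[\nabla F,\sigma(x_{r+1})\xi].
\]
The two new kernels have order $r+1$, and norms at most $\|\xi\|$ and $\sqrt{R-1}\,\|\xi\|$.
\item[(ii)] If $h$ is a scalar kernel of order $r$, then
\[
 [F,h]=[F,T]+\eps[\nabla F,\xi],
\]
where $T$ is a symmetric $r$-linear form with $|T|\leq\|h\|$, and $\xi$ is a vector kernel of order $r$ with $\|\xi\|\leq\sqrt{rR}\,\|h\|$.
\item[(iii)] If $T$ is a symmetric $r$-linear form and $p(x)=T(x,\ldots,x)$, then
\[
 [F,T]=\E[F(Z)\,\cW_\eps p(Z)]+\sum_{j=1}^{2r}\sum_{s=1}^r\eps^j[F,h_{j,s}],
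\]
where $h_{j,s}$ is a scalar kernel of order $s$ with $\|h_{j,s}\|\leq C_rR^{j/2}|T|$, and $C_r$ depends only on $r$.
\item[(iv)] If $\xi_1,\ldots,\xi_d$ are vector kernels of order $r$, then
\[
 \sum_b[\nabla\partial_b\psi,\xi_b]=[\nabla\psi,\zeta],\qquad\zeta=\sum_b\partial_bV(x_{r+1})\,\xi_b,\qquad\|\zeta\|^2=\sum_b\lambda_b\|\xi_b\|^2.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $g\in\cA$ and $v\in\R^d$, the definition of $\sigma$ gives $\E\ip{\nabla g}v=\E[g\ip Xv]+\E\ip{\nabla g}{\sigma v}$. Apply this to $F(Z)$ as a function of $X_{r+1}$, with $v=\xi(X_1,\ldots,X_r)$, and multiply by $n^{(r+1)/2}$. The norm bounds follow from isotropy and \eqref{eq:sigma}.

(ii) Let $\pi_i$ be the orthogonal projection on linear functions, acting on the $i$-th variable. We have the orthogonal decomposition
\[
 h=\pi_1\cdots\pi_rh+\sum_{i=1}^rh_i,\qquad h_i=\pi_1\cdots\pi_{i-1}(1-\pi_i)h.
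\]
The first term is an $r$-linear form, whose Hilbert--Schmidt and $L^2$ norms agree. Let $T$ be its symmetrization, which has the same bracket with $F$. Let $\xi=\sum_i\cS_ih_i$, where $\cS_i$ is $\cS$ acting on the $i$-th variable. Since $h_i$ is orthogonal to affine functions of $x_i$, Lemma \ref{lem:stein} shows that $\cS_ih_i$ is centered in $x_i$. It remains centered in the other variables. The identity follows from \eqref{eq:riesz}, and $\|\xi\|\leq\sqrt R\sum_i\|h_i\|\leq\sqrt{rR}\,\|h\|$.

(iii) Define the Appell polynomials $A_j$ of $\mu$, with values in symmetric tensors, by the formal identity $e^{\ip zx-\Lambda_1(z)}=\sum_j\ip{z^{\otimes j}}{A_j(x)}$. Then $A_0=1$, $A_1(x)=x$, and $\E A_j(X)=0$ for $j\geq1$. For a symmetric tensor $M$ of order $j$, we have $\partial_b\ip M{A_j}=\ip{M(e_b,\cdot)}{A_{j-1}}$. By the Poincar\'e inequality and induction, the map $M\mapsto\ip M{A_j}$ from tensors to $L^2(\mu)$ has norm at most $R^{(j-1)/2}$. Taking tensor products of these maps, we see that the kernel
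\[
 h_s=\sum_{\substack{j_1+\cdots+j_s=r\\ j_1,\ldots,j_s\geq1}}\ip T{A_{j_1}(x_1)\otimes\cdots\otimes A_{j_s}(x_s)}
\]
satisfies $\|h_s\|\leq2^rR^{(r-s)/2}|T|$. Note that $h_r=T$. Now take the part of degree $r$ in $z$ of
\[
 e^{\ip zZ-\Lambda_\eps(z)}=\prod_{i=1}^ne^{\ip{\eps z}{X_i}-\Lambda_1(\eps z)}.
\]
Since the tensors $z^{\otimes r}$ span the symmetric tensors, we obtain
\[
 \cW_\eps p(Z)=r!\,\eps^r\sum_{s=1}^r\ \sum_{i_1<\cdots<i_s}h_s(X_{i_1},\ldots,X_{i_s}).
\]
Therefore
\[
 \E[F(Z)\,\cW_\eps p(Z)]=\sum_{s=1}^r\frac{r!}{s!}\,\eps^{r-s}\prod_{i=0}^{s-1}(1-i\eps^2)\,[F,h_s].
\]
Expand the products. The only term without a power of $\eps$ is $[F,T]$, and $h_s$ only appears with powers $\eps^j$ such that $r-s\leq j\leq2r$. As $R\geq1$, the claim follows.

(iv) Write $\nabla\partial_b\psi=\partial_b\nabla\psi$ and integrate by parts in the $b$-th coordinate of $X_{r+1}$. The formula for $\|\zeta\|$ holds because $J$ is diagonal.
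\end{proof}

Only (iv) involves the numbers $\lambda_b$, which may be very large. We will use it once, at the end of each computation. This is what keeps our bounds linear in $I$.

\begin{proposition}\label{prop:exponential}
For every $n\geq2$,
\[
 I(\mu^n|\gamma)\leq\frac{4d(R-1)}{n-1}+6\cdot2^{-n/(2R)}I.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:score-sum} and \eqref{eq:riesz}, for every $F\in\cA$,
\begin{equation}\label{eq:start}
 \E[F(Z)f_b(Z)]=[F,u_b]=\eps[\nabla F,\sigma e_b].
\end{equation}
Since $I(\mu^n|\gamma)\leq I$, we may assume that $n\geq4R$. Let $m=\lfloor n/(2R)\rfloor-1\geq1$. Take $F=f_b$ in \eqref{eq:start} and apply (i) $m-1$ times, each time to the term containing $\nabla F$. Then sum over $b$ and apply (iv) to the last term. This gives
\[
 I(\mu^n|\gamma)=\sum_{r=1}^m\eps^r[f,\zeta_r],
\]
where $\zeta_r$ has order $r+1$. By Lemma \ref{lem:stein}, $\|\zeta_r\|^2\leq d(R-1)^r$ for $r<m$, and $\|\zeta_m\|^2\leq(R-1)^{m-1}RI$. Hence, by \eqref{eq:bessel},
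\[
 I(\mu^n|\gamma)\leq d(R-1)\sum_{r<m}t_r+RIt_m,\qquad t_r=n(R-1)^{r-1}\binom n{r+1}^{-1}.
\]
Here $t_1=2/(n-1)$. For $r<m$ we have $2R(r+2)\leq n$, so $t_{r+1}=\frac{(R-1)(r+2)}{n-r-1}t_r\leq t_r/2$. Thus $\sum_{r<m}t_r\leq4/(n-1)$ and $Rt_m\leq\frac23\,2^{1-m}\leq6\cdot2^{-n/(2R)}$.
\end{proof}

From now on $k\geq1$ is fixed, and $C_k$ denotes a constant that depends only on $k$ and may change from line to line. Define polynomials $P_j$, of degree at most $3j$, by the formal identity below, and let $q$ be the associated gradient field:
\[
 \sum_{j\geq1}\eps^jP_j=-\cW_\eps^{-1}\log D,\qquad q=\nabla\,\cW_\eps\sum_{j=1}^{k-1}\eps^jP_j.
\]
Then $q$ is a polynomial in $(\eps,x)$, and $q\equiv-\nabla\log D$ modulo $\eps^k$.

\begin{proposition}\label{prop:score}
If $n\geq C_kR$, then $\|f(Z)-q(Z)\|^2\leq C_k(R/n)^kI$.
\end{proposition}
\begin{proof}
Fix $b$, and let $\delta_b=(1-1/\lambda_b)^{1/2}$. By a \emph{term of weight} $j$ we mean an expression $\eps^j[F,h]$ or $\eps^j[\nabla F,h]$, where the kernel $h$ does not depend on $n$ or $F$, has order at most $C_k$, and satisfies $\|h\|\leq C_kR^{j/2}\delta_b$. By \eqref{eq:start} and \eqref{eq:sigma}, $\E[F(Z)f_b(Z)]$ is a term of weight $1$.

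Given a term of weight $j$, apply (i) if it contains $\nabla F$, then (ii), then (iii), each time to the part of weight $j$. The result is $\eps^j\E[F(Z)\cW_\eps p(Z)]$ for some polynomial $p$, plus at most $C_k$ terms of larger weight. Doing this successively for $j=1,\ldots,k-1$, we find, for $n\geq C_k$ and $F\in\cA$,
\begin{equation}\label{eq:normal-form}
 \E\big[F(Z)\,(f_b-\tilde q_b)(Z)\big]=\mathcal R_b(F),\qquad\tilde q_b=\cW_\eps\sum_{j=1}^{k-1}\eps^jp_{j,b}.
\end{equation}
The polynomials $p_{j,b}$ do not depend on $n$ or $F$, and $\mathcal R_b(F)$ is a sum of at most $C_k$ terms with weights between $k$ and $C_k$. We keep the terms whose kernel is zero, so that the list of types, orders and weights is the same for all $b$.

We claim that $\tilde q=q$. Let $F$ be a polynomial. By \eqref{eq:score-sum}, \eqref{eq:formal-mean} and Gaussian integration by parts, the left-hand side of \eqref{eq:normal-form} is the following polynomial in $\eps$:
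\[
 \int(\partial_bF-x_bF-F\tilde q_b)\,D\,d\gamma=-\int F\,(\partial_bD+\tilde q_bD)\,d\gamma.
\]
By \eqref{eq:bracket}, $\mathcal R_b(F)=O(\eps^k)$ as $n\to\infty$, so this polynomial is divisible by $\eps^k$. Since $F$ is arbitrary, $\partial_bD+\tilde q_bD\equiv0$ modulo $\eps^k$. Dividing by $D$ and applying $\cW_\eps^{-1}$ gives $p_{j,b}=\partial_bP_j$ for $j<k$, as claimed.

We have $f-q=\nabla\psi$ for some $\psi\in\cA$. Take $F=\partial_b\psi$ in \eqref{eq:normal-form} and sum over $b$. The left-hand side becomes $\|\nabla\psi(Z)\|^2$. On the right, corresponding terms of weight $j$ add up to $\eps^j[\nabla\psi,\zeta]$, for a vector kernel $\zeta$ with
\[
 \|\zeta\|^2\leq C_kR^j\sum_b\lambda_b\delta_b^2=C_kR^jI.
\]
For terms containing $\nabla F$ this is (iv). For the others, $\zeta$ has the $d$ scalar kernels as its coordinates, and we use $\lambda_b\geq1$. Since $j\geq k$ and $n\geq R$, \eqref{eq:bracket} yields
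\[
 \|\nabla\psi(Z)\|^2\leq C_k(R/n)^{k/2}\sqrt I\,\|\nabla\psi(Z)\|.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:fisher-expansion}
With the coefficients $\alpha_j$ of \eqref{eq:coefficients}, for every $n\geq1$,
\[
 \Big|I(\mu^n|\gamma)-\sum_{j=1}^{k-1}\frac{\alpha_j(\mu)}{n^j}\Big|\leq C_k\Big(\frac Rn\Big)^kI.
\]
\end{corollary}
\begin{proof}
Let
\[
 \Phi(\eps)=\int\big(2\operatorname{div}q-2\ip xq-|q|^2\big)D\,d\gamma.
\]
By \eqref{eq:formal-mean}, $\Phi$ is a polynomial of degree at most $C_k$, and $\Phi(n^{-1/2})=\E[2\ip fq-|q|^2](Z)$. Thus
\begin{equation}\label{eq:Phi}
 I(\mu^n|\gamma)=\Phi(n^{-1/2})+\|f(Z)-q(Z)\|^2.
\end{equation}
On the other hand, as formal series,
\[
 \Phi(\eps)=\int\frac{|\nabla D|^2}D\,d\gamma-\int|q+\nabla\log D|^2D\,d\gamma\equiv\sum_{j<k}\alpha_j\eps^{2j}\pmod{\eps^{2k}}.
\]

It remains to bound the coefficients of $\Phi$. Let $N\geq R$ be an integer, at most $C_kR$, from which Proposition \ref{prop:score} applies. By \eqref{eq:Phi} and $I(\mu^n|\gamma)\leq I$, we have $|\Phi(n^{-1/2})|\leq C_kI$ for $n\geq N$. So the polynomial $s\mapsto\Phi(s/\sqrt N)$ is bounded by $C_kI$ at $s=1,\frac12,\frac13,\ldots$. By Lagrange interpolation, its coefficients are bounded by $C_kI$. In other words, the coefficient of $\eps^j$ in $\Phi$ is bounded by $C_kR^{j/2}I$.

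For $n\geq N$, the result now follows from \eqref{eq:Phi} and Proposition \ref{prop:score}. For $n<N$, the quantity to be estimated is at most $C_kI\sum_{j=0}^{k-1}(R/n)^j$, which suffices because $R/n\geq1/C_k$.
\end{proof}

\section{Bounds on entropic convergence}\label{sec:bounds}
We no longer assume $\mu$ to be regular. We may assume that $H(\mu|\gamma)<\infty$, which is automatic in the log-concave case. The preceding estimates are affine in the Fisher information, so they can be integrated along $(\mu_t)$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $t>0$, Proposition \ref{prop:projection} and Corollary \ref{cor:K-logconcave} give $I((\mu_t)^n|\gamma)\leq\frac4{n+3}I(\mu_t|\gamma)$. The first inequality follows from \eqref{eq:debruijn} and \eqref{eq:flow}.

For the second, we argue as in \cite{Bal12}. Let $e^{-V}$ be the density of $\mu$. By Gibbs' inequality and convexity, the Shannon entropy of $(X_1+X_2)/2$ is at most $\E V((X_1+X_2)/2)\leq\E V(X_1)$, which is the Shannon entropy of $\mu$. After rescaling, this reads
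\[
 H(\mu|\gamma)-H(\mu^2|\gamma)\leq\frac d2\log2.
\]
The left-hand side is at least $H(\mu|\gamma)/5$ by the case $n=2$. Hence $4H(\mu|\gamma)\leq10d\log2\leq7d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:poincare}]
For \eqref{eq:poincare-1}, apply Proposition \ref{prop:projection} to $\mu_t$ with $K=R$, as Lemma \ref{lem:K-poincare} and \eqref{eq:flow} allow, and integrate in $t$. For \eqref{eq:poincare-2}, apply Proposition \ref{prop:exponential} to $\mu_t$ with the constant $1+e^{-2t}(R-1)\leq R$. This gives
\[
 I((\mu^n)_t|\gamma)\leq\frac{4d(R-1)}{n-1}\,e^{-2t}+6\cdot2^{-n/(2R)}I(\mu_t|\gamma),
\]
and we integrate again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Apply Corollary \ref{cor:fisher-expansion} to $\mu_t$ with $R=C_P(\mu)$ and integrate in $t$. We only need to check that
\begin{equation}\label{eq:formal-debruijn}
 \int_0^\infty\alpha_j(\mu_t)\,dt=c_j(\mu).
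\end{equation}
For $m\geq3$, the $m$-th cumulant of $\mu_t$ is $e^{-mt}\kappa_m$. By \eqref{eq:edgeworth}, the Edgeworth series $D^t$ of $\mu_t$ is therefore obtained from $D$ by multiplying each Hermite component of degree $l$ by $e^{-lt}$. Coefficient by coefficient, we thus have $\partial_tD^t=\Delta D^t-\ip x{\nabla D^t}$, and $D^t\to1$ as $t\to\infty$. Gaussian integration by parts gives $\frac d{dt}c_j(\mu_t)=-\alpha_j(\mu_t)$, and \eqref{eq:formal-debruijn} follows.

If the moments agree up to order $k+1$, then $\kappa_m=0$ for $3\leq m\leq k+1$, so $D\equiv1$ modulo $\eps^k$. As $\int D\,d\gamma=1$, the series $\int D\log D\,d\gamma$ is divisible by $\eps^{2k}$.
\end{proof}

\begin{remark}
The same proofs apply to weighted sums. If $\sum_i\theta_i^2=1$, the law $\nu$ of $\sum_i\theta_iX_i$ satisfies
\[
 H(\nu|\gamma)\leq2K\Big(\sum_i\theta_i^4\Big)H(\mu|\gamma),
\]
with $K=C_P(\mu)$ in general and $K=2$ in the log-concave case. For $d=1$, the bound with $K=C_P(\mu)$ is in \cite{Art04}. Also, Talagrand's inequality $W_2^2\leq2H$ and \eqref{eq:second-order} give $W_2(\mu^n,\gamma)\leq C\sqrt d/n$ for every even isotropic log-concave measure $\mu$.
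\end{remark}

We end with the optimality statements announced in the introduction.

\begin{proposition}\label{prop:optimal}
Let $d\geq1$.
\begin{enumerate}
\item[(a)] For every $R\geq1$ there is an isotropic measure $\mu$ on $\R^d$, with $C_P(\mu)\leq3R$ and $0<H(\mu|\gamma)<\infty$, such that $H(\mu^n|\gamma)\geq\frac{cR}{R+n}H(\mu|\gamma)$ for all $n\geq1$. Here $c>0$ is universal.
\item[(b)] There is an isotropic log-concave measure $\nu$ on $\R^d$ such that $H(\nu^n|\gamma)>H(\nu|\gamma)/n$ for all $n\geq2$.
\end{enumerate}
\end{proposition}
\begin{proof}
By taking products, it suffices to treat $d=1$. Let $Y$ have the Gamma density $p(y)\propto y^{1/R-1}e^{-y}$ on $(0,\infty)$, let $G$ be an independent standard Gaussian, and let $\mu$ be the law of
\[
 \frac{G+\sqrt R\,(Y-1/R)}{\sqrt2}.
\]
Then $\mu$ is isotropic, $\kappa_3^2=R/2$ and $\kappa_4=3R/2$. Its Shannon entropy is at least that of $G/\sqrt2$, so $H(\mu|\gamma)\leq\frac12\log2$. Since $e^yp(y)$ is non-increasing, $\mathbb P(Y>y)\leq p(y)$. For bounded locally Lipschitz $F$ with $F(0)=0$, it follows that
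\[
 \E F(Y)^2=\int_0^\infty2F(y)F'(y)\,\mathbb P(Y>y)\,dy\leq2\|F(Y)\|\,\|F'(Y)\|.
\]
Thus $Y$ has Poincar\'e constant at most $4$, and $C_P(\mu)\leq(1+4R)/2\leq3R$.

(a) By Theorem \ref{thm:expansion} with $k=2$, there is a universal $C$ such that $H(\mu^N|\gamma)\geq R/(48N)$ for all $N\geq CR$. Given $n$, choose a multiple $N$ of $n$ in $[CR,CR+n]$. Theorem \ref{thm:poincare}, applied to $\mu^n$, gives
\[
 H(\mu^n|\gamma)\geq H(\mu^N|\gamma)\geq\frac R{48(CR+n)},
\]
which proves (a) since $H(\mu|\gamma)\leq1$.

(b) Take $R=1$, so that $\mu$ is log-concave. In terms of the monic Hermite polynomials $h_l$,
\[
 D_1=\frac{\kappa_3}6h_3,\qquad D_2=\frac{\kappa_4}{24}h_4+\frac{\kappa_3^2}{72}h_6,
\]
and $D_3$ is a combination of $h_5,h_7,h_9$. Using $h_3^2=h_6+9h_4+18h_2+6$, we find
\[
 c_2=\int\Big(\frac{D_2^2}2-\frac{D_1^2D_2}2+\frac{D_1^4}{12}\Big)d\gamma
 =\frac{\kappa_4^2-6\kappa_3^2\kappa_4+7\kappa_3^4}{48}=-\frac1{96}.
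\]
Theorem \ref{thm:expansion} with $k=3$ gives $mH(\mu^m|\gamma)=\frac1{24}-\frac1{96m}+O(m^{-2})$. Hence $\nu=\mu^m$ has the required property when $m$ is large enough.
\end{proof}

\end{document}
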